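\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mcg}{\mathrm{Mod}_g}
\newcommand{\ml}{\mathcal{ML}_g}
\newcommand{\pml}{\mathcal{PML}_g}
\newcommand{\cc}{\mathcal{C}_g}
\newcommand{\qut}{\mathcal{Q}^1\mathcal{T}_g}
\newcommand{\qum}{\mathcal{Q}^1\mathcal{M}_g}
\newcommand{\R}{\mathbf{R}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\fil}{\mathrm{fill}}

\begin{document}

\title[Dense orbits of measured laminations]{The distribution of dense mapping class group orbits\\ of measured laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic distribution of every dense orbit of the mapping class group on the space of measured laminations of a closed, orientable surface, with an error term that saves a power for almost every orbit. This is the higher genus analogue of the theorem of Ledrappier and Nogueira on the linear action of $\mathrm{SL}(2,\mathbf{Z})$. In contrast with that theorem, the counting measures of a typical orbit have no non-zero limit under any normalization, and we identify their limit law. We also prove that every horospherical leaf in the moduli space of quadratic differentials whose lamination has no closed leaves equidistributes, and that Mirzakhani's count of filling curves is uniform in the topological type. The proofs combine Arana-Herrera's tracking method with a non-divergence estimate for geodesic currents.
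\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The linear action of $\mathrm{SL}(2,\mathbf{Z})$ on the plane is understood at three levels. Its orbits are discrete or dense according to whether the slope is rational or not. Its invariant Radon measures are classified \cite{Dan78}. Finally, the distribution of each dense orbit is known. Ledrappier \cite{Led99} and Nogueira \cite{Nog02} showed that there is a constant $c>0$ such that, for every $v \in \R^2$ of irrational slope and every $f \in C_c(\R^2\setminus\{0\})$,
\begin{equation}\label{eq:led}
\lim_{T \to \infty} \frac{1}{T} \sum_{A \in \mathrm{SL}(2,\mathbf{Z}),\ \|A\| \leq T} f(Av) = \frac{c}{|v|} \int_{\R^2} \frac{f(w)}{|w|}\, dw,
\end{equation}
where all norms are Euclidean. This is dual to the theorem of Dani and Smillie \cite{DS84} that every non-periodic horocycle equidistributes. Error terms for (\ref{eq:led}) are given in \cite{MW12}, and extensions to other lattices in \cite{GW07}.

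In genus $g \geq 2$ the role of the plane is taken by the space of measured laminations and that of $\mathrm{SL}(2,\mathbf{Z})$ by the mapping class group. Masur \cite{Mas85} proved that this action is ergodic for the Thurston measure. Lindenstrauss and Mirzakhani \cite{LM08}, and independently Hamenst\"adt \cite{Ham09}, classified its invariant Radon measures. Orbit closures are described in \cite{LM08}, and an orbit is dense exactly when the lamination has no closed leaves. Related results for horospherical foliations of invariant subvarieties are due to Smillie, Smillie, Weiss, and Ygouf \cite{SSWY24}.

At the third level, much is known about discrete orbits. Orbits of closed curves and of filling geodesic currents equidistribute after rescaling, by work of Mirzakhani \cite{Mir08,Mir16}, Erlandsson and Souto \cite{ES22}, and Rafi and Souto \cite{RS19}. Power savings were obtained by Eskin, Mirzakhani, and Mohammadi \cite{EMM22} for simple curves and by Arana-Herrera \cite{AH3} for filling curves. Translates of a bounded piece of a horospherical leaf under the Teichm\"uller flow also equidistribute effectively \cite{EMM22}. This gives information on a dense orbit at the scales where the associated Teichm\"uller ray is not far from the thick part. There are laminations with dense orbit whose rays never return there. To our knowledge no analogue of (\ref{eq:led}) was known in genus $g\geq 2$, even for almost every orbit.

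In this paper we solve this problem for every dense orbit. No recurrence or unique ergodicity is assumed, and the lamination need not fill the surface.

\subsection*{Statement of the main theorem.} Let $S_g$ be a closed, oriented surface of genus $g \geq 2$, let $\mcg$ be its mapping class group, and put $h := 6g-6$. Write $\ml$ for the space of non-zero measured laminations, $\nu$ for the Thurston measure, and $i(\cdot,\cdot)$ for the intersection pairing on the space $\cc$ of geodesic currents. The constant $b_g>0$ is that of the Teichm\"uller lattice point count in Theorem \ref{theo:bisector}.

Fix filling currents $\alpha,\beta \in \cc$. We measure the size of $\phi \in \mcg$ by $i(\alpha,\phi\beta)$. One example is the length of the image of a filling curve in a hyperbolic metric. For $\lambda \in \ml$, $f \in C_c(\ml)$, and $T>0$ define
\begin{gather*}
S(f,\lambda,T) := \sum_{\phi \in \mcg,\ i(\alpha,\phi\beta) \leq T} f(\phi\lambda),\\
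V_\lambda(T) := \nu\left(\{\zeta \in \ml \ | \ i(\beta,\zeta)/T \leq i(\lambda,\zeta) \leq 1\}\right),\\
\varepsilon_\lambda(T) := \min_{\phi \in \mcg} \left( i(\alpha,\phi\lambda) + i(\alpha,\phi\beta)/T \right).
\end{gather*}

\begin{theorem}\label{theo:main}
Let $\lambda \in \ml$ have no closed leaves. Then $\varepsilon_\lambda(T) \to 0$ as $T \to \infty$, and for every $f \in C_c(\ml)$,
\[
S(f,\lambda,T) = \frac{1}{b_g} \int_{\ml} f(\eta)\, V_\lambda\left(\frac{T}{i(\alpha,\eta)}\right) d\nu(\eta) + o\left(V_\lambda(T)\right).
\]
If $\alpha$ is a filling closed curve and $f$ is Lipschitz, the error is $O(V_\lambda(T)\, \varepsilon_\lambda(T)^{\kappa})$ with $\kappa = \kappa(g)>0$.
\end{theorem}

For non-zero $f \geq 0$ the leading term is comparable to $V_\lambda(T)$, so this is a true asymptotic formula. Theorem \ref{theo:main_strong} gives the dependence of the error on $f$ and $\lambda$. It implies an effective form of the density of the orbit, stated as Corollary \ref{cor:dense}.

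\subsection*{Typical orbits.} On the torus $V_\lambda(T)$ is asymptotic to a constant times $T/|\lambda|$, and the formula above becomes (\ref{eq:led}). In higher genus $V_\lambda(T)$ oscillates. Let $\qum$ be the moduli space of unit area quadratic differentials, $a_t$ the Teichm\"uller flow, and $\Re(q),\Im(q)$ the vertical and horizontal laminations of $q$. Define a function on $\qum$ and a family of measures on $\ml$ by
\begin{gather*}
\Theta(q) := \nu\left(\{\zeta \ | \ i(\Im(q),\zeta) \leq i(\Re(q),\zeta) \leq 1\}\right),\\
d\nu_q(\eta) := b_g^{-1}\, i(\alpha,\eta)^{-h/2}\, \Theta\left(a_{-\frac12 \log i(\alpha,\eta)}\, q\right) d\nu(\eta).
\end{gather*}

\begin{theorem}\label{theo:typical}
The following statements hold for $\nu$-almost every $\lambda \in \ml$.
\begin{enumerate}
\item $V_\lambda(T) = T^{h/2+o(1)}$ and $\varepsilon_\lambda(T) = T^{-1/2+o(1)}$.
\item Let $f \in C_c(\ml)$ and let $\log T$ be uniformly distributed in $[0,R]$. As $R \to \infty$, the variable $(i(\beta,\lambda)/T)^{h/2} S(f,\lambda,T)$ converges in law to $\nu_q(f)$, where $q$ has the Masur--Veech distribution.
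\item There is no function $A(T)>0$ for which the measures $S(\cdot,\lambda,T)/A(T)$ converge to a non-zero Radon measure on $\ml$.
\end{enumerate}
\end{theorem}

Thus the literal analogue of (\ref{eq:led}) is false, and so is the ratio ergodic theorem along these balls. Maucourant and Schapira \cite{MS14} found oscillations of this kind for Fuchsian groups of infinite covolume.

\subsection*{Horospheres in moduli space.} The horospherical leaf of $\lambda$ is the set of marked unit area differentials with $\Re(q)=\lambda$. It carries a natural measure $\mu_\lambda$, recalled in \S 2, and is exhausted by the sets
\[
W_\lambda(T) := \{q \ | \ \Re(q) = \lambda,\ i(\beta,\Im(q)) \leq T\}.
\]
The mass of $W_\lambda(T)$ is $V_\lambda(T)$. The next result is the analogue of the Dani--Smillie theorem.

\begin{theorem}\label{theo:horo}
Let $\lambda \in \ml$ have no closed leaves. As $T \to \infty$, the projections to $\qum$ of the measures $V_\lambda(T)^{-1}\mu_\lambda|_{W_\lambda(T)}$ converge to the Masur--Veech probability measure.
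\end{theorem}

The hypothesis is necessary. A closed leaf forces every differential in the horosphere to have a vertical cylinder of a fixed width.

\subsection*{Counting uniformly in the topological type.} The error term of \cite{AH3} depends on the type of the curve in an unspecified way. Our method shows that the asymptotic formula holds as soon as the length bound is large compared to the shortest curve of that type. For a filling current $\omega$ put $c(\omega) := \nu(\{\zeta \ | \ i(\omega,\zeta) \leq 1\})$.

\begin{theorem}\label{theo:count}
For a filling closed curve $\gamma$ let $L_\gamma := \min_{\phi} i(\alpha,\phi\gamma)$. Then
\[
\#\{\gamma' \in \mcg \cdot \gamma \ | \ i(\alpha,\gamma') \leq L\} = \frac{c(\alpha)\, c(\gamma)}{|\mathrm{Stab}(\gamma)|\, b_g}\, L^{h}\, (1+E),
\]
where $E \to 0$ as $L/L_\gamma \to \infty$, uniformly in $\gamma$. If $\alpha$ is a filling closed curve, then $E = O_\alpha((L_\gamma/L)^\kappa)$ with $\kappa = \kappa(g)>0$.
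\end{theorem}

\subsection*{Tracking in many charts.} The tracking method of \cite{AH3} replaces a mapping class by a rank one model, determined by a distance and two directions in Teichm\"uller space, and then counts the models. It discards a set of mapping classes that is smaller than the ball by a small power. This prevents a direct application to Theorem \ref{theo:main}. Of the roughly $T^h$ mapping classes in the ball, typically only $T^{h/2+o(1)}$ contribute to $S(f,\lambda,T)$, and all of them could be discarded.

We view $S(f,\lambda,T)$ as a sum over the orbit of the filling current $\omega = \lambda+\beta/T$, which degenerates as $T$ grows. The sum counts points in the long, thin region $\{i(\omega,\cdot) \leq 1\}$. We prove that most of this region is covered by pieces which become polynomially bounded after a change of marking, and that the number of pieces is controlled by the volume of the region. Tracking is then applied in each marking separately, and the errors add up to a small fraction of that volume. The covering statement is Proposition \ref{prop:nondiv}. It plays the role that non-divergence estimates such as \cite{MW02} play for unipotent flows.

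\subsection*{Organization of the paper.} Definitions and standard facts are collected in \S 2. In \S 3 we state the results we take from \cite{AH1,AH2,AH3} and run the tracking method in one marking. In \S 4 we prove the non-divergence estimate. In \S 5 we combine the two and deduce Theorem \ref{theo:count}. Theorems \ref{theo:main} and \ref{theo:typical} are proved in \S 6, and Theorem \ref{theo:horo} in \S 7.

\section{Background material}

\subsection*{Outline of this section.} We recall what we need about currents, laminations, and quadratic differentials. We then introduce the functions used to measure currents.

\subsection*{Geodesic currents.} The following facts are due to Bonahon \cite{Bon88}. The cone $\cc$, in which we include $0$, is projectively compact, and weighted closed curves are dense in it. The pairing $i$ is continuous, bilinear, and $\mcg$-invariant. The currents with $i(\sigma,\sigma)=0$ form $\ml \cup \{0\}$.

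A current $\omega$ is \emph{filling} if $i(\omega,\sigma)>0$ for all $\sigma \neq 0$. This is an open condition. The functions $i(\omega,\cdot)$ of any two filling currents have bounded ratio.

\subsection*{Measured laminations.} We identify measured laminations with measured foliations. The measure $\nu$ is $\mcg$-invariant and satisfies $\nu(sA) = s^h\nu(A)$. We normalize it as in \cite{AH3}. Call $\zeta \in \ml$ \emph{generic} if it is minimal, uniquely ergodic, and meets every closed geodesic. Almost every lamination is generic \cite{Mas82,Vee82}.

If $\zeta$ is generic and $i(\sigma,\zeta)=0$, then $\sigma$ is a multiple of $\zeta$. Indeed, the support of $\sigma$ consists of leaves of $\zeta$ and diagonals of complementary polygons, and diagonals carry no mass because they are isolated and not closed. It follows that, for every $\sigma \neq 0$,
\begin{equation}\label{eq:ae}
i(\sigma,\zeta)>0 \text{ and } \sigma+\zeta \text{ is filling, for $\nu$-almost every } \zeta.
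\end{equation}

Let $P = \{\gamma_j\}_{j=1}^{3g-3}$ be a pants decomposition. Dehn--Thurston coordinates $(m_j,t_j)_j$ identify $\ml\cup\{0\}$ with $(\R^2/\pm1)^{3g-3}$; see \cite{PH92}. Here $m_j = i(\zeta,\gamma_j) \geq 0$, and the Dehn twist about $\gamma_j$ replaces $t_j$ by $t_j+m_j$. If $m_j=0$, then $|t_j|$ is the weight of $\gamma_j$ in $\zeta$. In these coordinates, and in train track charts, $\nu$ is a multiple of Lebesgue measure. For every current $\sigma$, the function $i(\sigma,\cdot)$ is convex in train track charts; see \cite[Theorem A.1]{Mir04} and \cite[Theorem 4.1]{AH3}.

\subsection*{Quadratic differentials.} Let $\qut$ be the space of marked unit area quadratic differentials. The map $q \mapsto (\Re(q),\Im(q))$ is a homeomorphism onto the set of pairs $(\eta,\zeta)$ with $i(\eta,\zeta)=1$ and $i(\eta+\zeta,\cdot)>0$ on $\ml$ \cite{GM91}. For such a pair $\eta+\zeta$ is a filling current. The flow $a_t$ sends $(\eta,\zeta)$ to $(e^t\eta,e^{-t}\zeta)$.

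The leaf measure $\mu_\lambda$ is the image of $\nu|_{\{i(\lambda,\cdot)\leq 1\}}$ under $\zeta \mapsto (\lambda,\zeta/i(\lambda,\zeta))$. By (\ref{eq:ae}) this map is defined almost everywhere. The Masur--Veech measure on $\qut$ is proportional to $\int \mu_\eta \, d\nu(\eta)$. Its quotient on $\qum$ is finite, has full support, and is ergodic for $a_t$ \cite{Mas82,Vee82}.

\subsection*{Measuring currents.} There are finitely many simple closed curves whose intersection numbers embed $\ml\cup\{0\}$ properly in a Euclidean space \cite{FLP12}. Their sum is filling. A \emph{test family} is a finite list $\delta_1,\dots,\delta_k$ of closed curves containing such a system. Fix a test family, put $\delta := \sum_j \delta_j$, and define
\begin{gather*}
\I(\sigma) := (i(\delta_j,\sigma))_{j=1}^k, \qquad |\sigma| := i(\delta,\sigma), \qquad
\fil(\sigma) := \min_{\rho \in \ml,\ |\rho|=1} i(\sigma,\rho),\\
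D(\sigma,\sigma') := \sup_{\rho \in \cc,\ |\rho| \leq 1} |i(\sigma,\rho)-i(\sigma',\rho)|.
\end{gather*}
Euclidean spaces carry the $\ell^1$ norm. Lipschitz functions on $\ml$ are taken with respect to the distance $d(\eta,\eta') := \|\I(\eta)-\I(\eta')\|$. For a current $\omega$ and $M>0$ let
\begin{gather*}
\Omega(\omega) := \{\zeta \in \ml \ | \ i(\omega,\zeta) \leq 1\}, \qquad c(\omega) := \nu(\Omega(\omega)),\\
N(\omega,M) := \#\{\phi \in \mcg \ | \ |\phi\omega| \leq M\}, \qquad \ell_*(\omega) := \inf_{\phi \in \mcg} |\phi\omega|.
\end{gather*}
The last three quantities depend only on the orbit of $\omega$. For filling $\omega$ they are finite and the infimum is attained; see (\ref{eq:coarse}).

\subsection*{Notation.} Both $A \preceq B$ and $A=O(B)$ allow a constant depending on $g$ and the test family. Other dependences are shown as subscripts or stated in the text. We write $A \asymp B$ for $A \preceq B \preceq A$. For a Lipschitz function $F$, the norm $\|F\|$ is the sum of $\sup|F|$ and the Lipschitz constant.

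By compactness $i(\sigma,\rho) \preceq |\sigma||\rho|$. Hence $|\phi^{-1}\rho| \preceq |\phi\delta||\rho|$, and so
\begin{equation}\label{eq:Dlip}
D(\phi\sigma,\phi\sigma') \preceq |\phi\delta|\, D(\sigma,\sigma').
\end{equation}
The functions $|\cdot|$ and $\fil$ are $O(1)$-Lipschitz for $D$.

\section{Tracking in a fixed marking}

\subsection*{Outline of this section.} We quote three results of Arana-Herrera and combine them in Proposition \ref{prop:local}. The argument is that of \cite[\S 5]{AH3}, carried out for Lipschitz test functions.

\subsection*{Bisector counts and the tracking principle.} Fix a point $X$ of Teichm\"uller space and a set of Dehn--Thurston coordinates. The coordinates identify $\pml$ with a polyhedral sphere of dimension $h-1$, and we give $\pml$ the induced metric. A \emph{simplex} is a measurable set lying between a top dimensional open affine simplex in a facet and its closure.

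For $x \in \pml$ let $E(x)$ be the representative of unit extremal length on $X$. Let $\nu_X$ be the measure on $\pml$ for which $d\nu(sE(x)) = hs^{h-1}\,ds\,d\nu_X(x)$. For $\phi \in \mcg$ let $r_\phi$ be the Teichm\"uller distance from $X$ to $\phi X$. If $r_\phi>0$, let $x_\phi,y_\phi \in \pml$ be the classes of the vertical laminations of the geodesics from $X$ to $\phi X$ and from $X$ to $\phi^{-1}X$. By \cite[Proposition 3.5]{AH3}, for every filling current $\omega$,
\begin{equation}\label{eq:coarse}
e^{r_\phi} \preceq_\omega |\phi\omega|.
\end{equation}

The next two theorems hold with a common exponent $\kappa_0 = \kappa_0(g) \in (0,1)$. They are restated in \cite[Theorems 3.2 and 3.3]{AH3}.

\begin{theorem}[{\cite[Theorem 10.6]{AH1}}]\label{theo:bisector}
There is a constant $b_g>0$ such that, uniformly over simplices $U,U' \subseteq \pml$ and $R>0$,
\[
\#\{\phi \ | \ 0<r_\phi \leq R,\ x_\phi \in U,\ y_\phi \in U'\} = \frac{\nu_X(U)\,\nu_X(U')}{b_g}\, e^{hR} + O\left(e^{(h-\kappa_0)R}\right).
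\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 9.1]{AH2}}]\label{theo:track}
For every closed curve $\gamma$ there is a set $\mathcal{E}_\gamma \subseteq \mcg$ with $\#\{\phi \in \mathcal{E}_\gamma \ | \ r_\phi \leq R\} \preceq_\gamma e^{(h-\kappa_0)R}$ for all $R>0$, such that for all $\phi \notin \mathcal{E}_\gamma$ and all currents $\rho$ with $|\rho| \leq 1$,
\[
i(\rho,\phi\gamma) = e^{r_\phi}\, i(\rho,E(x_\phi))\, i(\gamma,E(y_\phi)) + O_\gamma\left(e^{(1-\kappa_0)r_\phi}\right).
\]
\end{theorem}

We include the finite stabilizer of $X$ in $\mathcal{E}_\gamma$. It is essential below that $\rho$ need not be filling and that $\mathcal{E}_\gamma$ does not depend on $\rho$.

\begin{theorem}[{\cite[Theorems 4.10 and 4.12]{AH3}}]\label{theo:lip}
In any fixed Dehn--Thurston coordinates, the function $i(\rho,\cdot)$ is $O(|\rho|)$-Lipschitz for every current $\rho$, and the map $E$ is Lipschitz.
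\end{theorem}

\subsection*{The limit measure.} Suppose $G$ is a function on $\ml \times \ml$ with $G(s\zeta,\eta)=G(\zeta,s\eta)$ for all $s>0$. Define
\[
\int G\, dm := \int_{\pml}\int_{\pml}\int_0^\infty G(sE(x),E(y))\, hs^{h-1}\, ds\, d\nu_X(x)\, d\nu_X(y).
\]
The integral of $G$ against $\nu$ in one variable is homogeneous of degree $-h$ in the other. The measure $\nu|_{\Omega(\sigma)}$ projects to $i(\sigma,E(x))^{-h}d\nu_X(x)$. Therefore, for every current $\sigma \neq 0$,
\begin{equation}\label{eq:m}
\int G\, dm = \int_{\Omega(\sigma)} \int_{\ml} G\left(\frac{\zeta}{i(\sigma,\zeta)},\eta\right) d\nu(\eta)\, d\nu(\zeta) = \int_{\Omega(\sigma)} \int_{\ml} G\left(\zeta,\frac{\eta}{i(\sigma,\eta)}\right) d\nu(\zeta)\, d\nu(\eta).
\end{equation}
In particular $m$ is $\mcg$-invariant in each variable. For filling $\omega$ and $\sigma$, the set $\{i(\omega,\zeta)\,i(\sigma,\eta) \leq R\}$ has measure $c(\omega)c(\sigma)R^h$.

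\begin{proposition}\label{prop:local}
There is $\kappa_1 = \kappa_1(g) \in (0,1)$ with the following property. Let $\Phi \colon \cc^k \to \R$ be Lipschitz for $D$ and supported in $\{\sum_j |\tau_j| \leq 1\}$. Then for every $L \geq 1$,
\[
\sum_{\phi \in \mcg} \Phi\left((\phi\delta_j/L)_j\right) = \frac{L^h}{b_g} \int \Phi\left((i(\delta_j,\eta)\,\zeta)_j\right) dm + O\left(\|\Phi\|\, L^{h-\kappa_1}\right).
\]
\end{proposition}

\begin{proof}
Put $\Psi(s,x,y) := \Phi((s\, i(\delta_j,E(y))\, E(x))_j)$. This function vanishes for $s$ larger than a constant $s_0$, and $\|\Psi\| \preceq \|\Phi\|$ by Theorem \ref{theo:lip}. We compare the term of $\phi$ in the sum with $\Psi(e^{r_\phi}/L,x_\phi,y_\phi)$.

By (\ref{eq:coarse}), both vanish unless $e^{r_\phi} \preceq L$. There are $O(L^h)$ such $\phi$, and $O(L^{h-\kappa_0})$ of them lie in some $\mathcal{E}_{\delta_j}$. For the others Theorem \ref{theo:track} gives
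\[
D\left(\phi\delta_j/L,\ (e^{r_\phi}/L)\, i(\delta_j,E(y_\phi))\, E(x_\phi)\right) \preceq L^{-\kappa_0}.
\]
So the sum equals $\sum_{r_\phi>0} \Psi(e^{r_\phi}/L,x_\phi,y_\phi) + O(\|\Phi\| L^{h-\kappa_0})$.

Let $0<\epsilon\leq1$. Partition $(0,s_0]$ into $O(\epsilon^{-1})$ intervals and $\pml$ into $O(\epsilon^{1-h})$ simplices, all of diameter at most $\epsilon$. On each product cell $\Psi$ varies by $O(\epsilon\|\Phi\|)$, and Theorem \ref{theo:bisector} counts the mapping classes in the cell with error $O(L^{h-\kappa_0})$. Summing over the cells gives the stated leading term, with error
\[
O\left(\|\Phi\|\left(\epsilon L^h + \epsilon^{1-2h}L^{h-\kappa_0}\right)\right).
\]
Take $\kappa_1 = \kappa_0/(2h)$ and $\epsilon = L^{-\kappa_1}$.
\end{proof}

\section{Non-divergence in the space of geodesic currents}

\subsection*{Outline of this section.} For $K>0$ consider the compact set
\[
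\G_K := \{\sigma \in \cc \ | \ |\sigma| \leq K,\ \fil(\sigma) \geq 1/K\}.
\]
We show that if $\omega$ is filling and $\ell_*(\omega) \leq 1$, then $\omega+\zeta$ lies in $\mcg \cdot \G_K$ for most $\zeta \in \Omega(\omega)$. Proposition \ref{prop:nondiv} proves this for the Thurston measure and Proposition \ref{prop:nondiv_orbit} for orbit points. No constant in this section depends on $\omega$.

\subsection*{Shadows.} We start with an upper bound for $N(\omega,M)$. The proof is modelled on Sullivan's use of shadows \cite{Sul79}.

\begin{lemma}\label{lem:shadow}
Let $\omega$ be filling and $M>0$. To each $\phi$ with $M/2<|\phi\omega| \leq M$ one can assign an open set $\mathrm{Sh}(\phi) \subseteq \Omega(\omega)$ of measure $\succeq M^{-h}$, so that every lamination lies in $O(1)$ of these sets and
\begin{equation}\label{eq:shadow}
i(\phi^{-1}\delta,\rho) \asymp i(\omega/M + M\zeta,\rho) \quad \text{for all } \zeta \in \mathrm{Sh}(\phi),\ \rho \in \cc.
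\end{equation}
Consequently $N(\omega,M) \preceq c(\omega)M^h$.
\end{lemma}

\begin{proof}
Let $1/2 \leq |\sigma| \leq 1$. By (\ref{eq:ae}) there is $\zeta$ such that $\sigma+\zeta$ is filling and $i(\sigma,\zeta)<1$. These conditions are open in $(\sigma,\zeta)$. By compactness we can choose, for each such $\sigma$, an open set $A(\sigma)$ of measure $\succeq 1$ on which $i(\sigma,\zeta) \leq 1$ and $i(\sigma+\zeta,\cdot) \asymp |\cdot|$.

Set $\mathrm{Sh}(\phi) := M^{-1}\phi^{-1}A(\phi\omega/M)$. This set lies in $\Omega(\omega)$, has measure $\succeq M^{-h}$, and satisfies (\ref{eq:shadow}). If it meets $\mathrm{Sh}(\phi')$, then $|\phi'\rho| \asymp |\phi\rho|$ for all $\rho$. Taking $\rho = \phi^{-1}\delta$ gives $|\phi'\phi^{-1}\delta| \preceq 1$, which leaves $O(1)$ choices of $\phi'$. Hence $O(c(\omega)M^h)$ mapping classes satisfy $M/2<|\phi\omega| \leq M$. Summing over $M,M/2,M/4,\dots$ gives the last claim.
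\end{proof}

\subsection*{Pants decompositions.} The next two lemmas produce markings adapted to a current.

\begin{lemma}\label{lem:bers}
For every filling current $\sigma$ there is a pants decomposition $P$ with $i(\sigma,P) \preceq i(\sigma,\sigma)^{1/2}$.
\end{lemma}

\begin{proof}
By density and projective compactness, there is a weighted primitive closed curve whose intersection function is within a factor $2$ of $i(\sigma,\cdot)$. So we may assume that $\sigma$ is a primitive filling curve. Aougab, Gaster, Patel, and Sapir \cite{AGPS17} proved that a closed curve with at most $n\geq1$ self-intersections has length $O(\sqrt{n})$ in some hyperbolic metric on $S_g$. Let $P$ be a Bers pants decomposition for that metric. By the collar lemma, $i(\sigma,P)$ is at most a constant times the length of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:graph}
There is a finite set of pants decompositions, called standard, with the following property. For every pants decomposition $P$ there is $\phi_P \in \mcg$ such that $\phi_P P$ is standard and
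\[
|\phi_P\sigma| \preceq |\sigma| + i(\sigma,P) \quad \text{for all } \sigma \in \cc.
\]
\end{lemma}

\begin{proof}
Realize $P$ and the $\delta_j$ as geodesics in a hyperbolic metric. Their union is a graph whose complementary regions are discs. Let $Y$ be a subgraph that is minimal among those containing $P$ and having this property. Then $Y$ has no vertex of valence one. Each pair of pants contains exactly one complementary disc, since otherwise an edge between two different discs could be deleted. Thus $\chi(Y)=4-4g$, and $Y$ has at most $12g-12$ edges once vertices of valence two are ignored.

It follows that an orientation preserving homeomorphism $\phi_P$ carries $(Y,P)$ to one of finitely many models. The pants decompositions of these models are the standard ones. In each model graph fix loops homotopic to the $\delta_j$. Pulling them back represents the curves $\phi_P^{-1}\delta_j$ by loops in $Y$ that pass $O(1)$ times through each point. A closed geodesic $\sigma$ not contained in the original graph meets $Y$ at most $|\sigma|+i(\sigma,P)$ times. This proves the inequality for such $\sigma$, and their multiples are dense in $\cc$.
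\end{proof}

Fix Dehn--Thurston coordinates for each standard pants decomposition.

\begin{lemma}\label{lem:cover}
There is a constant $C_0$ such that, for every filling $\omega$ with $\ell_*(\omega) \leq 1$ and every $H \geq 1$,
\begin{gather}
c(\omega) \preceq N(\omega,C_0), \label{eq:cN}\\
\nu\left(\{\zeta \in \Omega(\omega) \ | \ \ell_*(\omega+\zeta) > H\}\right) \preceq c(\omega)/H. \label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
We may assume $|\omega| \leq 1$. For $\zeta \in \Omega(\omega)$ the filling current $\omega+\zeta$ has bounded self-intersection. By Lemma \ref{lem:bers} there are a constant $C_1$ and a pants decomposition $P$ with $i(\omega+\zeta,P) \leq C_1$.

Let $\mathcal{P}$ be the set of all pants decompositions $P = \{\gamma_j\}$ with $i(\omega,P) \leq C_1$. For $P \in \mathcal{P}$ put $p_j := i(\omega,\gamma_j)>0$, and let $(m_j,t_j)$ be the standard coordinates of $\phi_P\zeta$. Lemma \ref{lem:graph} gives $|\phi_P\omega| \preceq 1$. The point with coordinates $(0,t_j)_j$ is the multicurve $\sum_j |t_j|\phi_P\gamma_j$, so Theorem \ref{theo:lip} yields
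\[
i(\omega,\zeta) = \sum_j p_j|t_j| + O\Big(\sum_j m_j\Big).
\]
Hence, for a constant $C_2$, the set $\Omega(\omega)$ is covered by the boxes
\[
B_P := \{\zeta \ | \ m_j \leq C_1,\ |t_j| \leq C_2/p_j \text{ for all } j\}, \qquad P \in \mathcal{P},
\]
and $\nu(B_P) \asymp \prod_j p_j^{-1}$.

For $n \in \mathbf{Z}^{3g-3}$ let $\mathsf{T}^n$ be the multitwist about $\phi_PP$ with exponents $n_j$. A curve $\mathsf{T}^{-n}\delta_l$ is obtained from $\delta_l$ by inserting $O(|n_j|)$ copies of $\phi_P\gamma_j$ for each $j$. Therefore
\begin{equation}\label{eq:twistbound}
|\mathsf{T}^n\phi_P\omega| \preceq 1+\sum_j |n_j|\,p_j.
\end{equation}
The exponents $|n_j| \leq 1/p_j$ give at least $\prod_j p_j^{-1}$ mapping classes $\phi$ with $|\phi\omega| \leq C_0$, for a suitable constant $C_0$. A given $\phi$ arises from $O(1)$ elements of $\mathcal{P}$, because $\phi P$ is standard. With Lemma \ref{lem:shadow} we get
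\begin{equation}\label{eq:boxes}
c(\omega) \leq \sum_{P \in \mathcal{P}} \nu(B_P) \preceq N(\omega,C_0) \preceq c(\omega).
\end{equation}
This proves (\ref{eq:cN}).

Now suppose $\zeta \in B_P$ has $m_j \geq 1/H$ for all $j$. Choose $n_j$ with $|t_j+n_jm_j| \leq m_j$ and $|n_j| \leq |t_j|/m_j \leq C_2H/p_j$. Then $\mathsf{T}^n\phi_P\zeta$ has bounded coordinates, and $|\mathsf{T}^n\phi_P\omega| \preceq H$ by (\ref{eq:twistbound}). So $\ell_*(\omega+\zeta) \preceq H$. The remaining part of $B_P$ has measure $O(\nu(B_P)/H)$. Summing with (\ref{eq:boxes}) and changing $H$ by a constant factor gives (\ref{eq:tail}).
\end{proof}

\subsection*{Non-divergence estimates.} It remains to bound $\fil$ from below. A current that barely fills has many short translates by (\ref{eq:cN}), and a first moment bound shows that this is rare.

\begin{proposition}\label{prop:nondiv}
For every filling $\omega$ with $\ell_*(\omega) \leq 1$ and every $K>0$,
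\[
\nu\left(\{\zeta \in \Omega(\omega) \ | \ \omega+\zeta \notin \mcg\cdot\G_K\}\right) \preceq c(\omega)\, K^{-1/(2h)}.
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be filling with $|\sigma| \leq 1$. Choose $\rho \in \ml$ with $i(\sigma,\rho)=1$ and $|\rho| = 1/\fil(\sigma)$. In Dehn--Thurston coordinates, the unit neighborhood of the segment from $0$ to $\rho$ has measure $\succeq |\rho|$. By Theorem \ref{theo:lip}, $i(\sigma,\cdot) \preceq 1$ on this neighborhood. Together with (\ref{eq:cN}) this gives
\begin{equation}\label{eq:fill}
1/\fil(\sigma) \preceq c(\sigma) \preceq N(\sigma,C_0).
\end{equation}

Let $H \geq 1$. By the invariance of $\nu$ and Lemma \ref{lem:shadow},
\[
\int_{\ml} N(\omega+\zeta,C_0H)\, d\nu(\zeta) \leq \sum_{|\phi\omega| \leq C_0H} \nu\left(\{\zeta \ | \ |\phi\zeta| \leq C_0H\}\right) \preceq c(\omega)H^{2h}.
\]
By Markov's inequality and (\ref{eq:tail}), every $\zeta \in \Omega(\omega)$ outside a set of measure $O(c(\omega)/H)$ satisfies $N(\omega+\zeta,C_0H) \leq H^{2h+1}$ and $|\phi(\omega+\zeta)| \leq H$ for some $\phi$. Applying (\ref{eq:fill}) to $\sigma = \phi(\omega+\zeta)/H$ gives $\fil(\phi(\omega+\zeta)) \succeq H^{-2h}$. Thus $\phi(\omega+\zeta) \in \G_{CH^{2h}}$ for a constant $C$. This proves the proposition for $K \geq C$, and it is trivial for $K<C$.
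\end{proof}

\begin{proposition}\label{prop:nondiv_orbit}
For every filling $\omega$ with $\ell_*(\omega) \leq 1$ and all $1 \leq K \leq L$,
\[
\#\{\phi \ | \ |\phi\omega| \leq L,\ \omega+\phi^{-1}\delta/L \notin \mcg\cdot\G_K\} \preceq c(\omega)\, L^h K^{-1/(2h)}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shadow} we may discard the $\phi$ with $|\phi\omega| \leq L/K$. Let $M = 2^{-n}L \geq L/K$ with $n \geq 0$, let $M/2<|\phi\omega| \leq M$, and let $\zeta \in \mathrm{Sh}(\phi)$. Since $ML \geq 1$, (\ref{eq:shadow}) gives
\[
i(\omega+\phi^{-1}\delta/L,\cdot) \asymp i(\omega+(M/L)\zeta,\cdot).
\]
So the left side is within a factor $CL/M$ of $i(\omega+\zeta,\cdot)$, for a constant $C$. If $\phi$ belongs to the set being counted, it follows that $\omega+\zeta \notin \mcg\cdot\G_{KM/(CL)}$ for every $\zeta \in \mathrm{Sh}(\phi)$. By Lemma \ref{lem:shadow} and Proposition \ref{prop:nondiv}, the number of these $\phi$ is
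\[
O\left(c(\omega)\,M^h\,(KM/L)^{-1/(2h)}\right).
\]
Summing over $n$ finishes the proof.
\end{proof}

\section{Uniform equidistribution for orbits of filling currents}

\subsection*{Outline of this section.} We prove an equidistribution theorem for orbits of pairs of currents in which the relative error depends on the pair only through $\ell_*$. We then extend it to continuous test functions and deduce Theorem \ref{theo:count}.

\subsection*{A partition of unity.} The following functions distribute a current among the markings in which it has bounded geometry.

\begin{lemma}\label{lem:partition}
For every $K \geq 1$ there is a function $w \colon \cc \to [0,1]$, supported in $\G_{2K}$ and $O(K^{2h+3})$-Lipschitz for $D$, such that $\sum_{u \in \mcg} w(u\sigma) \leq 1$ for all $\sigma$, with equality on $\mcg\cdot\G_K$.
\end{lemma}

\begin{proof}
Using cutoffs of $|\cdot|$ and $\fil$, choose an $O(K)$-Lipschitz function $\chi \colon \cc \to [0,1]$ equal to $1$ on $\G_K$ and supported in $\G_{2K}$. Set
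\[
w(\sigma) := \chi(\sigma)\Big/\max\Big\{1,\sum_{v \in \mcg} \chi(v\sigma)\Big\}.
\]
Suppose $\sigma$ and $v\sigma$ both lie in $\G_{2K}$. The simple curves of the test family fill, so
\[
|v\delta| = |v^{-1}\delta| \preceq \sum_{\delta_j \text{ simple}} |v^{-1}\delta_j| \leq 2K \sum_{\delta_j \text{ simple}} i(\sigma,v^{-1}\delta_j) \leq 2K|v\sigma| \leq 4K^2.
\]
Hence $w$ is unchanged if the sum is restricted to the $v$ with $|v\delta| \preceq K^2$. By Lemma \ref{lem:shadow} this leaves $O(K^{2h})$ terms, and by (\ref{eq:Dlip}) each is $O(K^3)$-Lipschitz. Finally, $\sum_u w(u\sigma) = \min\{1,\sum_v \chi(v\sigma)\}$.
\end{proof}

\subsection*{From one marking to all markings.} All the results in the introduction are deduced from the next estimate.

\begin{theorem}\label{theo:uniform}
There is $\kappa_2 = \kappa_2(g)>0$ with the following property. Let $F \colon \R^k \times \R^k \to \R$ be Lipschitz and supported in the ball of radius $R$ about the origin. Let $\omega_1,\omega_2$ be currents whose sum $\omega$ is filling. Then
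\begin{multline*}
\sum_{\phi \in \mcg} F\left(\I(\phi\omega_1),\I(\phi\omega_2)\right) \\
= \frac{1}{b_g} \int F\left(i(\omega_1,\zeta)\,\I(\eta),\ i(\omega_2,\zeta)\,\I(\eta)\right) dm + O_R\left(\|F\|\, c(\omega)\, \ell_*(\omega)^{\kappa_2}\right).
\end{multline*}
\end{theorem}

\begin{proof}
By rescaling we may assume $R=1$ and $\|F\|=1$. The sum and the integral are both $O(c(\omega))$, by Lemma \ref{lem:shadow} and (\ref{eq:m}). So we may assume $L := 1/\ell_*(\omega) \geq 1$. Put $\sigma_1 := L\omega_1$, $\sigma_2 := L\omega_2$, and $\sigma := L\omega$. Then $\ell_*(\sigma)=1$ and $c(\sigma)L^h = c(\omega)$. Let $K := L^{\kappa_1/(4h+5)}$ and take $w$ from Lemma \ref{lem:partition}.

Only the $\phi$ with $|\phi\sigma| \leq L$ contribute to the sum. Multiply the term of $\phi$ by $\sum_u w(u\sigma+u\phi^{-1}\delta/L)$. By Proposition \ref{prop:nondiv_orbit} this changes the sum by $O(c(\omega)K^{-1/(2h)})$. For fixed $u$ substitute $\phi' = u\phi^{-1}$, and note that $i(\delta_j,\phi\omega_l) = i(u\sigma_l,\phi'\delta_j/L)$. The modified sum becomes
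\[
\sum_u \sum_{\phi'} \Phi_u\left((\phi'\delta_j/L)_j\right),
\]
where
\[
\Phi_u\left((\tau_j)_j\right) := F\left((i(u\sigma_1,\tau_j))_j,\ (i(u\sigma_2,\tau_j))_j\right)\, w\Big(u\sigma+\sum_j \tau_j\Big).
\]

The function $\Phi_u$ is zero unless $|u\sigma| \leq 2K$, which holds for $O(c(\sigma)K^h)$ elements $u$. For these $u$, it is supported in $\{\sum_j|\tau_j| \leq 2K\}$ and $\|\Phi_u\| \preceq K^{2h+3}$. Apply Proposition \ref{prop:local} to $\Phi_u(2K\,\cdot)$, with $2KL$ in place of $L$. The errors add up to
\[
O\left(c(\sigma)K^h \cdot K^{2h+4} \cdot (KL)^{h-\kappa_1}\right) = O\left(c(\omega)K^{4h+4}L^{-\kappa_1}\right) = O\left(c(\omega)/K\right).
\]
In the leading term for $u$ replace $\zeta$ by $u\zeta$. The leading terms then add up to
\[
\frac{L^h}{b_g} \int F\left(i(\sigma_1,\zeta)\,\I(\eta),\ i(\sigma_2,\zeta)\,\I(\eta)\right) \sum_u w\left(u(\sigma+|\eta|\zeta)\right) dm.
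\]

Use the second formula of (\ref{eq:m}) to normalize $|\eta|=1$. The integrand then vanishes unless $\zeta \in \Omega(\sigma)$. By Proposition \ref{prop:nondiv}, replacing the sum over $u$ by $1$ costs $O(c(\omega)K^{-1/(2h)})$. After rescaling $\zeta$ by $L$, what remains is the leading term in the statement. The theorem follows with $\kappa_2 = \kappa_1/(2h(4h+5))$.
\end{proof}

\begin{corollary}\label{cor:weak}
Fix $H \in C_c(\cc \times \cc)$. Uniformly over pairs with filling sum $\omega = \omega_1+\omega_2$, as $\ell_*(\omega) \to 0$,
\[
\sum_{\phi \in \mcg} H(\phi\omega_1,\phi\omega_2) = \frac{1}{b_g} \int H\left(i(\omega_1,\zeta)\,\eta,\ i(\omega_2,\zeta)\,\eta\right) dm + o(c(\omega)).
\]
\end{corollary}

\begin{proof}
Choose $R$ so that $H$ is supported in $\{|\sigma_1|+|\sigma_2| < R-1\}$, and let $\epsilon>0$. The map $\I$ embeds $\ml\cup\{0\}$ properly. So there is a Lipschitz function $F$ supported in the ball of radius $R$ with
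\[
|H(\sigma_1,\sigma_2)-F(\I(\sigma_1),\I(\sigma_2))| < \epsilon
\]
for all $\sigma_1,\sigma_2 \in \ml\cup\{0\}$. By compactness the same inequality holds whenever $\sigma_1+\sigma_2$ has small enough self-intersection. Since $i(\phi\omega,\phi\omega) \preceq \ell_*(\omega)^2$, it holds on the whole orbit once $\ell_*(\omega)$ is small. By Lemma \ref{lem:shadow} and (\ref{eq:m}), replacing $H$ by $F$ changes each side by $O_R(\epsilon\, c(\omega))$. Apply Theorem \ref{theo:uniform} and let $\epsilon \to 0$.\end{proof}

For $0<\epsilon\leq 1/2$ fix $\epsilon^{-1}$-Lipschitz functions $\psi_\pm$ on $[0,\infty)$ with
\begin{equation}\label{eq:psi}
\mathbf{1}_{[0,1-\epsilon]} \leq \psi_- \leq \mathbf{1}_{[0,1]} \leq \psi_+ \leq \mathbf{1}_{[0,1+\epsilon]}.
\end{equation}
When $\alpha$ is a closed curve we always include it in the test family. In that case $\psi_\pm(i(\alpha,\sigma))$ is a function of $\I(\sigma)$. It extends to $\R^k$ with bounded support and norm $O(1/\epsilon)$, because $i(\alpha,\sigma) \asymp |\sigma|$.

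\begin{proof}[Proof of Theorem \ref{theo:count}]
Take $\omega_1 = \gamma/L$ and $\omega_2=0$, so that $c(\omega) = c(\gamma)L^h$ and $\ell_*(\omega) \asymp_\alpha L_\gamma/L$. The count, multiplied by $|\mathrm{Stab}(\gamma)|$, lies between the two sums $\sum_\phi \psi_\pm(i(\alpha,\phi\omega_1))$. Their leading terms are $b_g^{-1}c(\alpha)c(\omega)(1+O(\epsilon))$. The first claim follows from Corollary \ref{cor:weak} by letting $\epsilon \to 0$. If $\alpha$ is a closed curve, Theorem \ref{theo:uniform} gives $|E| \preceq_\alpha \epsilon+\epsilon^{-1}\ell_*(\omega)^{\kappa_2}$. Take $\epsilon = \min\{1/2,\ell_*(\omega)^{\kappa_2/2}\}$, and note that $E=-1$ when $L<L_\gamma$.
\end{proof}

\section{The distribution of dense orbits}

\subsection*{Outline of this section.} We apply the results of \S 5 to the pair $(\lambda,\beta/T)$, whose sum is the filling current
\[
\omega_T := \lambda+\beta/T.
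\]
We first show that $\ell_*(\omega_T) \to 0$ when $\lambda$ has no closed leaves, and that $c(\omega_T)$ is comparable to $V_\lambda(T)$. We then prove Theorems \ref{theo:main} and \ref{theo:typical}.

\subsection*{Shortening a lamination.} Note that $\varepsilon_\lambda(T) \asymp_\alpha \ell_*(\omega_T)$.

\begin{lemma}\label{lem:short}
If $\lambda$ has no closed leaves, then $\ell_*(\omega_T) \to 0$ as $T \to \infty$.
\end{lemma}

\begin{proof}
It suffices to show that $\ell_*(\lambda)=0$. Since $i(\omega_T,\omega_T) \to 0$, Lemma \ref{lem:bers} gives, for every $\epsilon>0$, a pants decomposition $P$ with $i(\lambda,P) \leq \epsilon$. Let $(m_j,t_j)$ be the standard coordinates of $\phi_P\lambda$. If $m_j=0$, then $t_j=0$ because $\lambda$ has no closed leaves. If $m_j>0$, a power of a Dehn twist makes $|t_j| \leq m_j$. Hence $\ell_*(\lambda) \preceq \epsilon$.
\end{proof}

\subsection*{The size of the leading term.} The next inequality is classical for full Dehn twists \cite{FLP12}; compare also \cite{Luo10}. We include a proof of the form we need.

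\begin{lemma}\label{lem:twist}
Let $\gamma$ be a pants curve and suppose $i(\zeta,\gamma)>0$. Let $\zeta^s$ be obtained from $\zeta$ by adding $s>0$ to the twist coordinate of $\gamma$. Then for every current $\sigma$,
\[
|i(\sigma,\zeta^s) - s\, i(\sigma,\gamma)| \leq i(\sigma,\zeta).
\]
\end{lemma}

\begin{proof}
We may take $\sigma$ to be a closed curve. Put $n := i(\sigma,\gamma)$ and represent $\zeta$ by a foliation transverse to $\gamma$. Then $\zeta^s$ is obtained by cutting along $\gamma$ and regluing after a rotation through transverse measure $s$. For both foliations, arcs of lifts of $\gamma$ minimize transverse measure in the universal cover. So both intersection numbers can be computed with representatives of $\sigma$ that cross $\gamma$ exactly $n$ times. Inserting an arc of measure $s$ at each crossing gives $i(\sigma,\zeta^s) \leq i(\sigma,\zeta)+ns$.

For the lower bound assume $n>0$ and take one such representative for each foliation. Lift them so that they cross the same sequence of lifts $\tilde\gamma_j$ of $\gamma$, each oriented towards the left of $\sigma$. Let $A_j$ and $A_j'$ be their subarcs from $\tilde\gamma_j$ to $\tilde\gamma_{j+1}$. Let $x_j$ and $y_j$ be the signed measures from $A_j$ to $A_j'$ along $\tilde\gamma_j$ and $\tilde\gamma_{j+1}$.

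Then $|x_j-y_j|$ is at most the total measure of $A_j$ and $A_j'$. If $x_jy_j \geq 0$ this is the triangle inequality. Otherwise the two arcs cross, and we apply the triangle inequality on each side of a crossing. The regluing gives $x_{j+1}-y_j = \pm s$ with a sign independent of $j$, and $x_{j+n}=x_j$. Summing over a period and taking infima gives $ns \leq i(\sigma,\zeta)+i(\sigma,\zeta^s)$.
\end{proof}

\begin{proposition}\label{prop:volume}
For all $T>0$ we have $V_\lambda(T) \leq 2^hc(\omega_T)$. There is a constant $C$ such that $V_\lambda(T) \geq 4^{-h}c(\omega_T)$ for all $T \geq C|\beta|/|\lambda|$.
\end{proposition}

\begin{proof}
The set defining $V_\lambda(T)$ lies in $2\Omega(\omega_T)$, which gives the first bound. For the second, choose a simple curve $\gamma$ of the test family with $i(\lambda,\gamma) \succeq |\lambda|$, and put $s := 3/i(\lambda,\gamma)$. If $C$ is large, then $s\,i(\beta,\gamma) \leq T$. For almost every $\zeta \in \Omega(\omega_T)$, Lemma \ref{lem:twist} gives
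\[
2 \leq i(\lambda,\zeta^s) \leq 4, \qquad i(\beta,\zeta^s) \leq 2T.
\]
So $\zeta^s/4$ lies in the set defining $V_\lambda(T)$. The map $\zeta \mapsto \zeta^s$ is a translation in Dehn--Thurston coordinates and preserves $\nu$.
\end{proof}

Changing $T$ by a bounded factor changes $c(\omega_T)$ by a bounded factor. Hence, for large $T$, we have $V_\lambda(T/i(\alpha,\eta)) \asymp V_\lambda(T)$ uniformly for $\eta$ in a compact subset of $\ml$.

\subsection*{Proof of the main theorem.} Write $\mathcal{M}(f,\lambda,T)$ for the leading term in Theorem \ref{theo:main}. That theorem follows from Lemma \ref{lem:short} and the next statement.

\begin{theorem}\label{theo:main_strong}
Let $Z \subseteq \ml$ be compact, let $\lambda \in Z$, and let $f$ be continuous with support in $Z$.
\begin{enumerate}
\item If $\lambda$ has no closed leaves, then $S(f,\lambda,T) = \mathcal{M}(f,\lambda,T)+o(V_\lambda(T))$.
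\item If $\alpha$ is a filling closed curve and $f$ is Lipschitz, then for $T \geq T_0(\beta,Z)$,
\[
S(f,\lambda,T) = \mathcal{M}(f,\lambda,T) + O_{\alpha,Z}\left(\|f\|\, V_\lambda(T)\, \varepsilon_\lambda(T)^{\kappa_2/2}\right).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $f \geq 0$. Write $f = \tilde f \circ \I$ with $\tilde f \in C_c(\R^k)$ non-negative. In case (2) choose $\tilde f$ with $\|\tilde f\| \preceq \|f\|$ and with support bounded in terms of $Z$. With $\psi_\pm$ as in (\ref{eq:psi}) put
\[
H_\pm(\sigma_1,\sigma_2) := \tilde f(\I(\sigma_1))\, \psi_\pm(i(\alpha,\sigma_2)).
\]
Then $S(f,\lambda,T)$ lies between the two sums $\sum_\phi H_\pm(\phi\lambda,\phi\beta/T)$. By the first formula of (\ref{eq:m}) with $\sigma=\lambda$, their leading terms are
\[
\frac{1}{b_g} \int_{\Omega(\lambda)} \int_{\ml} f(\eta)\, \psi_\pm\left(\frac{i(\alpha,\eta)\,i(\beta,\zeta)}{T\, i(\lambda,\zeta)}\right) d\nu(\eta)\, d\nu(\zeta).
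\]
These lie between $\mathcal{M}(f,\lambda,(1-\epsilon)T)$ and $\mathcal{M}(f,\lambda,(1+\epsilon)T)$.

For $1/2 \leq r \leq 2$ let $f_r(\eta) := r^hf(r\eta)$. A change of variables gives $\mathcal{M}(f,\lambda,rT) = \mathcal{M}(f_r,\lambda,T)$. By Proposition \ref{prop:volume},
\[
|\mathcal{M}(f,\lambda,rT)-\mathcal{M}(f,\lambda,T)| \preceq_{\alpha,Z} c(\omega_T)\, \sup|f_r-f|.
\]
In case (1), apply Corollary \ref{cor:weak} and Lemma \ref{lem:short} and let $\epsilon \to 0$. This gives the error $o(c(\omega_T))$.

In case (2), Theorem \ref{theo:uniform} gives the error $O_{\alpha,Z}(\|f\|c(\omega_T)(\epsilon+\epsilon^{-1}\ell_*(\omega_T)^{\kappa_2}))$. For $T \geq |\beta|$ we have $\ell_*(\omega_T) \preceq_Z 1$, and we take $\epsilon = \min\{1/2,\ell_*(\omega_T)^{\kappa_2/2}\}$. In both cases Proposition \ref{prop:volume} replaces $c(\omega_T)$ by $V_\lambda(T)$.
\end{proof}

\begin{corollary}\label{cor:dense}
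Let $\alpha$ be a filling closed curve and let $Z \subseteq \ml$ be compact. Suppose $\lambda$ has no closed leaves. For all large $T$ and all $\eta \in Z$ there is $\phi \in \mcg$ with $i(\alpha,\phi\beta) \leq T$ and
\[
d(\phi\lambda,\eta) \leq \varepsilon_\lambda(T)^{\kappa_2/(2h+4)}.
\]
\end{corollary}

\begin{proof}
Let $r$ be the right side and put $f := \max\{0,1-d(\cdot,\eta)/r\}$. Then $\|f\| \preceq 1/r$, and $\int f\,d\nu \succeq r^h$ by Theorem \ref{theo:lip}. In Theorem \ref{theo:main_strong}(2) the leading term is at least a constant times $r^hV_\lambda(T)$, while the error is at most a constant times $r^{h+1}V_\lambda(T)$. So $S(f,\lambda,T)>0$ for large $T$.
\end{proof}

\subsection*{Oscillation of typical orbits.} The difference with the torus comes from the following fact.

\begin{lemma}\label{lem:theta}
The function $\Theta$ takes values in $(0,\infty)$ and is not essentially bounded.
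\end{lemma}

\begin{proof}
The set defining $\Theta(q)$ is bounded because $\Re(q)+\Im(q)$ is filling, and it contains a neighborhood of $\Im(q)/2$.

Let $\gamma_1,\gamma_2$ be simple closed curves meeting once. Since $g \geq 2$, there is an essential simple closed curve $\gamma$ disjoint from both. The non-empty open set
\[
U := \{\zeta \ | \ i(\gamma_2,\zeta)<i(\gamma_1,\zeta)<1\}
\]
is invariant under the Dehn twist about $\gamma$. In Dehn--Thurston coordinates, a small ball in $U$ around a point with $i(\gamma,\zeta)>0$ has pairwise disjoint images under the powers of this twist. So $\nu(U)=\infty$.

Let $U_0 \subseteq U$ be compact. Then $\Theta(q) \geq \nu(U_0)$ whenever $(\Re(q),\Im(q))$ is close enough to $(\gamma_1,\gamma_2)$. Such $q$ form an open set, which is non-empty by (\ref{eq:ae}) and therefore has positive measure. The number $\nu(U_0)$ can be arbitrarily large.
\end{proof}

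\begin{proof}[Proof of Theorem \ref{theo:typical}]
By the theorems of Birkhoff and Fubini, almost every $\lambda$ is generic and equals $\Re(q)$ for some $q$ whose forward orbit equidistributes in $\qum$. Fix such $\lambda$ and $q$, and put $\xi := \Im(q)$. Constants in this proof may depend on $q$, $\alpha$, and $\beta$.

(1) For large $t$, equidistribution provides $t' = t+o(t)$ and $\phi$ such that $\phi a_{t'}q$ lies in a fixed compact set. Thus $e^{t'}\phi(\lambda+e^{-2t'}\xi)$ lies in a fixed compact set of filling currents. Let $T=e^{2t}$. Since $i(\beta,\cdot) \asymp i(\lambda+\xi,\cdot)$, the function $i(\omega_T,\cdot)$ is within a factor $e^{o(t)}$ of $i(\lambda+e^{-2t'}\xi,\cdot)$. Hence $\ell_*(\omega_T) = e^{-t+o(t)}$ and $c(\omega_T) = e^{ht+o(t)}$. Now use Proposition \ref{prop:volume}.

(2) For currents $\sigma_1 \neq 0$ and $\sigma_2$ with filling sum define
\[
J(\sigma_1,\sigma_2) := \frac{1}{b_g} \iint f(\eta)\, \mathbf{1}\left[i(\alpha,\eta)\,i(\sigma_2,\zeta) \leq i(\sigma_1,\zeta) \leq 1\right] d\nu(\zeta)\, d\nu(\eta).
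\]
The support of the integrand is locally uniformly bounded. By homogeneity and (\ref{eq:ae}), equality occurs in either inequality only on a null set. So $J$ is continuous. It is also $\mcg$-invariant and homogeneous of degree $-h$, and
\[
\mathcal{M}(f,\lambda,T) = J(\lambda,\beta/T), \qquad \nu_{q'}(f) = J(\Re(q'),\Im(q')).
\]
Put $T(t) := i(\beta,\lambda)e^{2t}$ and $Y(t) := e^{-ht}S(f,\lambda,T(t))$. We claim that
\begin{equation}\label{eq:claim}
\text{if } t_n \to \infty,\ a_{t_n}q \to q' \text{ in } \qum, \text{ and } \Im(q') \text{ is generic, then } Y(t_n) \to \nu_{q'}(f).
\end{equation}

Choose $\phi_n$ with $\lambda_n := e^{t_n}\phi_n\lambda \to \Re(q')$ and $\xi_n := e^{-t_n}\phi_n\xi \to \Im(q')$. The currents $\beta_n := e^{-t_n}\phi_n\beta/i(\beta,\lambda)$ satisfy $i(\beta_n,\lambda_n)=1$ and $i(\beta_n,\xi_n) \to 0$. They are bounded because $\Re(q')+\Im(q')$ is filling. Any limit has intersection $0$ with $\Im(q')$ and $1$ with $\Re(q')$, so it equals $\Im(q')$. Therefore
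\[
e^{-ht_n}\mathcal{M}(f,\lambda,T(t_n)) = J(\lambda_n,\beta_n) \to \nu_{q'}(f).
\]
Moreover $e^{-ht_n}c(\omega_{T(t_n)}) = c(\lambda_n+\beta_n)$ is bounded. So (\ref{eq:claim}) follows from Theorem \ref{theo:main}.

Given $\epsilon>0$, choose a compact set of differentials with generic horizontal lamination that has probability greater than $1-\epsilon$. By (\ref{eq:claim}) and the continuity of $J$, it has a neighborhood $U$ such that $|Y(t)-\nu_{a_tq}(f)|<\epsilon$ for all large $t$ with $a_tq \in U$. Since $a_tq$ equidistributes, (2) follows.

(3) Suppose such a normalization exists. The forward orbit of $q$ is dense, so by (\ref{eq:claim}) almost all the measures $\nu_{q'}$ are proportional to one another. Hence there are positive functions $C$ and $\theta$ with $\Theta(a_sq') = C(q')\theta(s)$ for almost every $(s,q')$. For almost every $(s,s')$, the functions $\Theta\circ a_s$ and $\Theta\circ a_{s'}$ then have an almost everywhere constant ratio. They have the same law on $(0,\infty)$, so this ratio is $1$. By ergodicity $\Theta$ is almost everywhere constant, which contradicts Lemma \ref{lem:theta}.
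\end{proof}

\section{Equidistribution of horospheres}

\subsection*{Outline of this section.} We show that the sets $W_\lambda(T)$ carry little mass near their boundary. We then unfold integrals over a horosphere into sums over the orbit of $(\lambda,\beta/T)$ and prove Theorem \ref{theo:horo}. This is the duality used in \cite{Led99}, applied in the opposite direction.

\subsection*{Thin shells.} Here we use the convexity of intersection numbers.

\begin{lemma}\label{lem:shell}
Let $\lambda \in \ml$ and $0<\epsilon \leq 1/2$. For all $T \geq T_0(\lambda,\beta,\epsilon)$,
\[
V_\lambda((1+\epsilon)T)-V_\lambda(T) \preceq \epsilon\, V_\lambda(T).
\]
\end{lemma}

\begin{proof}
Divide $\ml$ into finitely many closed simplicial cones $Q$ with disjoint interiors, each lying in a train track chart. Take them narrow enough that each carries a linear function $n_Q$ with $n_Q \leq i(\beta,\cdot) \leq (1+\epsilon)n_Q$. Put
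\[
v_Q(x) := \nu\left(\{\zeta \in Q \ | \ n_Q(\zeta) \leq 1,\ i(\lambda,\zeta) \leq x\, n_Q(\zeta)\}\right), \qquad v := \sum_Q v_Q.
\]
Then $v_Q(x)$ is proportional to the volume of a sublevel set of the convex function $i(\lambda,\cdot)$ on the simplex $\{n_Q=1\}$. If this function has no zero on the simplex, then $v_Q(x)=0$ for small $x$. Otherwise, for $r \geq 1$, the homothety of ratio $1/r$ about a zero maps the sublevel set at $rx$ into the one at $x$. In both cases $v_Q(rx) \leq r^{h-1}v_Q(x)$ for $1 \leq r \leq 4$ and small $x$.

On the set measured by $V_\lambda((1+\epsilon)T)-V_\lambda(T)$ we have $n_Q \leq 2T$ and
\[
(1+\epsilon)^{-2}/T < i(\lambda,\zeta)/n_Q(\zeta) \leq (1+\epsilon)/T.
\]
So its measure is at most $(2T)^h((1+\epsilon)^{3(h-1)}-1)\,v(1/T)$. Finally $T^hv(1/T) \leq 3^hc(\omega_T)$, and Proposition \ref{prop:volume} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:horo}]
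Let $\varphi \in C_c(\qut)$ and put $\overline{\varphi} := \sum_\phi \varphi\circ\phi$. Every function in $C_c(\qum)$ has this form. With $\psi = \psi_+$ as in (\ref{eq:psi}), define on $\ml \times \cc$
\[
H(\eta,\sigma) := \psi(i(\eta,\sigma)) \int \varphi(q)\, \psi(i(\sigma,\Im(q)))\, d\mu_\eta(q).
\]
This function is continuous by dominated convergence. If $H(\eta,\sigma) \neq 0$, then some $q \in \operatorname{supp}\varphi$ satisfies $\eta = \Re(q)$ and $i(\sigma,\Re(q)+\Im(q)) \leq 3$. So $H$ has compact support, and it extends to an element of $C_c(\cc\times\cc)$.

For $s \geq 0$ we have $H(\eta,s\eta) = \psi(s)\mu_\eta(\varphi)$. For $T \geq i(\lambda,\beta)$, unfolding gives
\[
\sum_\phi H(\phi\lambda,\phi\beta/T) = \int \overline{\varphi}(q)\, \psi(i(\beta,\Im(q))/T)\, d\mu_\lambda(q).
\]
By Corollary \ref{cor:weak}, Lemma \ref{lem:short}, Proposition \ref{prop:volume}, and (\ref{eq:m}), this equals
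\[
\frac{1}{b_g}\int \mu_\eta(\varphi)\,d\nu(\eta) \cdot \int \psi(i(\beta,\Im(q))/T)\, d\mu_\lambda(q) + o(V_\lambda(T)).
\]
By Lemma \ref{lem:shell}, replacing $\psi$ by $\mathbf{1}_{[0,1]}$ in both expressions costs $O_\varphi(\epsilon V_\lambda(T))$. Letting $\epsilon \to 0$ shows that the measures in the theorem converge vaguely to a multiple of the Masur--Veech measure. It remains to check that no mass escapes.

Up to the factor $2^{-h}-4^{-h}$, the measure $\mu_\lambda|_{W_\lambda(T)}$ is the image of $\nu$ restricted to
\[
Z_T := \{\zeta \ | \ 1/4 \leq i(\lambda,\zeta) \leq 1/2,\ i(\beta,\zeta) \leq T\, i(\lambda,\zeta)\} \subseteq \Omega(\omega_T).
\]
Let $T$ be so large that $\ell_*(\omega_T) \leq 1$, and let $K \geq 1$. By Proposition \ref{prop:nondiv}, for every $\zeta \in Z_T$ outside a set of measure $O(c(\omega_T)K^{-1/(2h)})$ there is $u \in \mcg$ with $|u\omega_T|+|u\zeta| \leq K$. There are $O(c(\omega_T)K^h)$ possible $u$. Since $i(u\lambda,u\zeta) \geq 1/4$, the laminations $u\lambda$ that occur lie in a compact set $A_K \subseteq \ml$ depending only on $K$.

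For $r>0$ and $\eta \in A_K$ put
\[
p_r(\eta) := \nu\left(\{\zeta' \ | \ |\zeta'| \leq K,\ \fil(\eta+\zeta') \leq r\}\right).
\]
These functions are upper semicontinuous, and by (\ref{eq:ae}) they decrease to $0$ as $r \to 0$. By Dini's theorem there is $r = r(K)$ with $p_r \leq K^{-h-1}$ on $A_K$. After discarding a further set of measure $O(c(\omega_T)/K)$, we have $\fil(u\lambda+u\zeta) > r$. The corresponding differentials then lie in a compact subset of $\qum$ that depends only on $K$. As $c(\omega_T) \preceq V_\lambda(T)$ and $K$ is arbitrary, the limit is a probability measure.
\end{proof}

\end{document}
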